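\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb}

\newenvironment{proof}[1][]{\noindent{\bf Proof#1:} }{\hspace*{\fill}$\square$\medskip\par}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E\,}}
\def\P{{\mathbb P}}
\def\VV{{\mathcal V}}
\def\eps{\varepsilon}
\def\one{{\mathbf 1}}
\def\Fl{F_c^{\rm lat}}
\def\be#1\ee{\begin{equation}#1\end{equation}}

\title{The Critical Force for Interfaces\\ among Heavy-Tailed Obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We find, up to factors depending only on $d$, the force needed to drive an elastic interface over $\Z^d$ through Poisson obstacles with an arbitrary distribution of strengths. This yields a necessary and sufficient condition for infinite pinning in the lattice quenched Edwards--Wilkinson model in every dimension. For $d\ge3$ we also prove positive mean speed under the optimal moment assumption.
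\end{abstract}

{\bf AMS Subject Classification:}\
Primary: 60K37. Secondary: 60K35, 60G55, 82C44.

{\bf Keywords:}\ depinning, infinite pinning, quenched Edwards--Wilkinson model, Poisson obstacles, heavy tails.

\section{Introduction: pinning of interfaces}

\subsection{An interface among obstacles}

The quenched Edwards--Wilkinson model is the standard description of an elastic interface pushed through a disordered medium. It is used for dislocations, magnetic domain walls and phase boundaries; see \cite{NF} and the survey \cite{W}. Its basic feature is the depinning transition: the obstacles stop the interface if the driving force is small, and are expected to give way if it is large.

An \emph{interface} is a function $v:\Z^d\to\R$. Under a driving force $F$, the site $x$ is pulled upwards by the \emph{load}
\[
  \eta_v(x):=\Delta v(x)+F,\qquad \Delta v(x):=\sum_{z\sim x}\big(v(z)-v(x)\big),
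\]
where the sum runs over nearest neighbours. At height $y$ in the column over $x$, the medium can withstand a load of at most $f(x,y)\ge0$. We call $v$ \emph{stable at $x$} if
\be\label{stable}
  \Delta v(x)+F\le f(x,v(x)).
\ee
A \emph{barrier} is a non-negative function that is stable at every site. An interface that starts from height zero and advances only at unstable sites never crosses a barrier. The \emph{critical force} is
\[
  F_c:=\sup\{F:\ \textrm{a barrier exists almost surely}\}\in[0,\infty].
\]
We consider two kinds of media.
\begin{itemize}
\item \emph{Poisson medium.} Let $\nu$ be a measure on $(0,\infty)$ such that $\bar\nu(a):=\nu[a,\infty)$ is finite for all $a>0$. The obstacles $(x,y,a)$ form a Poisson process on $\Z^d\times\R\times(0,\infty)$ with intensity $dy\,\nu(da)$ in each column. We put $f(x,y):=a$ if $(x,y,a)$ is an obstacle and $f(x,y):=0$ otherwise. The mark $a$ is the \emph{strength} of the obstacle. The critical force is denoted by $F_c(\nu)$.
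\item \emph{Lattice medium.} The heights are integers, and $f(x,j)=\xi(x,j)$ are independent copies of a random variable $\xi\ge0$. The critical force is denoted by $\Fl$.
\end{itemize}

The simplest dynamics in the lattice medium is Leschhorn's automaton \cite{Le}, in which every unstable site advances by one unit at each step. If one height stays bounded, then so do the neighbouring ones, and the interface converges to a barrier. Thus, almost surely, every site stops if $F<\Fl$, and every height tends to infinity if $F>\Fl$.

\subsection{Finite and infinite critical force}

For bounded strengths the critical force is obviously finite. For unbounded ones it need not be, because the interface visits many obstacles and comes to rest on unusually strong ones. The case $F_c=\infty$ is called \emph{infinite pinning}. Our subject is the question of which distributions of strengths lead to it.

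The known sufficient conditions for $F_c<\infty$ require exponential moments. For a continuum model with $d=1$, Coville, Dirr and Luckhaus \cite{CDL} excluded non-negative stationary solutions at large forces, and Dondl and Scheutzow \cite{DS1} proved that the speed is positive. For interfaces over $\Z^d$, positive speed at large forces was obtained in all dimensions in \cite{DS2}. Bodineau and Teixeira \cite{BT} developed a renormalization approach to lattice interfaces. Further references, including recent work on geometric motions, can be found in \cite{FI}.

In the opposite direction, Dirr, Dondl and Scheutzow \cite{DDS} constructed barriers for small forces. Dondl, Jesenko and Scheutzow \cite[Section 2]{DJS1} showed that, for $d=1$ and integer-valued $\xi$, the lattice medium has a barrier for every integer
\[
  F<\E\sup_{j\ge0}\big(\xi(0,j)-j\big).
\]
The right hand side is infinite exactly when $\E\xi^2=\infty$. The same authors studied infinite pinning in \cite{DJS2}. In particular, they proved that it occurs in a continuum model if some moment of order below $\frac12+\frac1d$ is infinite.

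For the lattice medium these results leave open the whole range between an infinite second moment and a finite exponential moment. We close this gap in every dimension.

\section{Main results}

\subsection{The order of the critical force}

For $0\le s\le1$ put
\[
  \psi_d(s):=\begin{cases}\sqrt s,& d=1,\\ s\log(e/s),& d=2,\\ s,& d\ge3,\end{cases}
\]
and let $\psi_d(s):=1$ for $s\ge1$. Define
\[
  s(a):=a\,\bar\nu(a),\qquad I_d(\nu):=\int_0^\infty\psi_d(s(a))\,da .
\]

\begin{thm}\label{t:main}
For every $d\ge1$ there exist constants $c_d,C_d\in(0,\infty)$ such that for every Poisson medium
\[
  c_d\,I_d(\nu)\le F_c(\nu)\le C_d\,I_d(\nu).
\]
In particular, $F_c(\nu)=\infty$ if and only if $I_d(\nu)=\infty$.
\end{thm}

No regularity of $\nu$ is assumed. Below, $\asymp$ means equality up to factors depending only on $d$.

\begin{rem}{\rm
If all obstacles have strength $a$ and their density $\rho$ satisfies $\rho a\le1$, we obtain
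\[
  F_c\asymp\begin{cases}\rho^{1/2}a^{3/2},& d=1,\\ \rho a^2\log\frac{e}{\rho a},& d=2,\\ \rho a^2,& d\ge3.\end{cases}
\]
The first line is Friedel's law \cite{Fr}, and the last one is the strong pinning law of Labusch \cite{La}. For a curvature driven line, the square root dependence on the density was proved in \cite{CDO}.
}\end{rem}

\begin{rem}{\rm
Let $\nu_k$ be the restriction of $\nu$ to $[2^k,2^{k+1})$. Theorem \ref{t:main} and the inequalities of Section \ref{ss:dec} give $F_c(\nu)\asymp\sum_{k\in\Z}F_c(\nu_k)$. So the contributions of different scales add up linearly, although for $d\le2$ each of them is nonlinear in the density.
}\end{rem}

\subsection{A criterion for infinite pinning}

\begin{thm}\label{t:lattice}
In the lattice medium, $\Fl<\infty$ if and only if
\be\label{crit}
\begin{cases}
 \int_0^\infty\sqrt{a\,\P(\xi\ge a)}\,da<\infty,& d=1,\\[2pt]
 \E\xi^2\log(2+\xi)<\infty,& d=2,\\[2pt]
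 \E\xi^2<\infty,& d\ge3.
\end{cases}
\ee
\end{thm}

For example, let $\P(\xi\ge a)\sim a^{-\alpha}(\log a)^{-\beta}$. The critical exponent is $\alpha=3$ for $d=1$ and $\alpha=2$ for $d\ge2$. At this exponent the critical force is finite exactly when $\beta>2$ for $d\le2$, and exactly when $\beta>1$ for $d\ge3$. In particular, a line may be pinned at every force although $\E\xi^3<\infty$.

\subsection{Motion above the critical force}

Consider now real heights and continuous time, as in the semi-discrete model of \cite{DS2}. Let $g(x,\cdot)$, $x\in\Z^d$, be random continuous functions such that $g(x,y)\le\xi(x,\lfloor y\rfloor)$ for some lattice medium $\xi$. Let $u$ be any measurable solution of
\be\label{ode}
  \partial_tu_t(x)=\big(\Delta u_t(x)+F-g(x,u_t(x))\big)_+,\qquad u_0=0 .
\ee

\begin{thm}\label{t:motion}
{\rm (i)} If \eqref{crit} holds and $F>\Fl+2d$, then almost surely $u_t(x)\to\infty$ for all $x$.

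{\rm (ii)} If $d\ge3$ and $\E\xi^2<\infty$, then for all $x$ and $t\ge0$
\[
  \E u_t(x)\ge\big(F-C\,(\E\xi+\E\xi^2)\big)\,t,
\]
where $C$ depends only on $d$.
\end{thm}

The moment assumptions are optimal. Indeed, suppose that \eqref{crit} fails and that $g(x,\cdot)$ attains the value $\xi(x,j)$ in each interval $[j,j+1)$. Take a lattice barrier for the force $F+2d$ and move its heights to the points where these values are attained. The result is a non-negative stationary supersolution of \eqref{ode}, and $F$ is arbitrary.

\subsection{Concluding remark}

Two questions are not settled here. For $d\le2$ we show that the interface escapes under \eqref{crit}, but not that its speed is positive. Also, our proofs use the invariance of the medium under separate vertical shifts of the columns. Continuum media made of obstacles with a fixed shape lack this invariance, and we make no claim about them.

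\section{Proofs}

Up to Section \ref{ss:upper} inclusive, the medium is Poisson. The letters $c,C$ denote positive constants that depend only on $d$ and may change from line to line.

\subsection{Preliminaries}

Almost surely, each function $f(x,\cdot)$ is locally bounded and upper semicontinuous, because the sets $\{y:f(x,y)\ge a\}$, $a>0$, are locally finite. We will use three elementary properties of the model.
\medskip

{\bf Monotonicity.} If $v$ is stable at $x$, $w\le v$ and $w(x)=v(x)$, then $w$ is stable at $x$. This is the static form of Middleton's no-passing rule \cite{Mi}. By upper semicontinuity, a finite pointwise limit of functions stable at $x$ is stable at $x$. The same holds for a finite pointwise infimum $w$ of such functions: choose $v_n$ in the family with $v_n(x)\to w(x)$ and pass to the limit in
\[
  \sum_{z\sim x}w(z)-2d\,v_n(x)+F\le f(x,v_n(x)).
\]

Put $v_0:=0$ and
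\[
  v_{m+1}(x):=\min\Big\{y\ge0:\ \sum_{z\sim x}v_m(z)-2d\,y+F\le f(x,y)\Big\}.
\]
This sequence increases and stays below every barrier, and its limit is a barrier whenever it is finite. Hence the existence of a barrier is a measurable event. It is invariant under translations of $\Z^d$, so its probability is $0$ or $1$. In the latter case the least barrier is a stationary random field. The same iteration, with frozen boundary values and, if necessary, a lower starting level, shows that all least functions used below are jointly measurable in the obstacles and the boundary values.
\medskip

{\bf Shear invariance.} For every deterministic $\varphi:\Z^d\to\R$, the medium
\[
  f^\varphi(x,y):=f(x,y+\varphi(x))
\]
has the same law as $f$. In physics this is called statistical tilt symmetry \cite{SVBO,NF}.
\medskip

{\bf Scaling.} Multiplying all heights, strengths and forces by the same positive number preserves \eqref{stable}. It also preserves the product of a strength and a density.
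\medskip

The next lemma shows that finitely many unstable sites do not matter.

\begin{lem}\label{l:finite}
Let $F>F_c(\nu)$. Then almost surely there is no non-negative function that is stable outside a finite set.
\end{lem}

\begin{proof}
Otherwise there are a deterministic finite set $B$ and a number $K>0$ such that, with positive probability, some $v\ge0$ is stable outside $B$ and satisfies $\eta_v\le K$ on $B$. For $\lambda>0$ let $\varphi:=K(\lambda-\Delta)^{-1}\one_B\ge0$, so that
\[
  \Delta\varphi=\lambda\varphi-K\one_B .
\]
By Fourier inversion and dominated convergence, $\eps:=\sup_x\lambda\varphi(x)$ tends to $0$ as $\lambda\to0$. With positive probability a function $v$ as above exists for the medium $f^\varphi$. Then $v+\varphi$ is a barrier for the medium $f$ and the force $F-\eps$. Hence $F-\eps\le F_c(\nu)$, which is false for small $\lambda$.
\end{proof}

\subsection{A decomposition}\label{ss:dec}

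The function $\psi_d$ is concave, non-decreasing and vanishes at zero. Hence it is subadditive, and $\psi_d(Ks)\le K\psi_d(s)$ for $K\ge1$. For $b\in[a/2,a]$ we have $s(a)/2\le s(b)\le2s(a/2)$. Therefore,
\be\label{block}
  \frac a4\,\psi_d(s(a))\le\int_{a/2}^a\psi_d(s(b))\,db\le a\,\psi_d(s(a/2)).
\ee
Summing over $a=2^k$, $k\in\Z$, we get
\be\label{dyadic}
  \frac12\,I_d(\nu)\le\sum_k2^k\psi_d(s(2^k))\le4\,I_d(\nu).
\ee
Since $\psi_d(s)\ge\min(1,s)$, inequality \eqref{block} also shows that
\be\label{decay}
  I_d(\nu)<\infty\quad\Longrightarrow\quad s(a)\le1/a\ \textrm{ for all large }a .
\ee

Split the obstacles into independent classes according to the interval $[2^k,2^{k+1})$ containing their strength. The class $k$ has density $\rho_k:=\nu[2^k,2^{k+1})$. By subadditivity, $\psi_d(s(2^k))\le\sum_{j\ge k}\psi_d(2^j\rho_j)$. Inserting this into \eqref{dyadic} and changing the order of summation gives
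\be\label{classes}
  I_d(\nu)\le4\sum_k2^k\psi_d(2^k\rho_k).
\ee

\subsection{A lower bound in dimension one}\label{ss:low1}

We add the classes one at a time, from weak to strong, and show that each class increases the force that can be held. As in \cite{DJS1}, a stable function is built from left to right so that its slope has a positive drift. Here the pieces between strong obstacles are supplied by the previous step of the induction.

Consider the functions $v:\{0,1,2,\dots\}\to[0,\infty)$ with $v(0)=0$ that are stable at all $x\ge1$. Let $\sigma(\nu,F)$ be the value at $1$ of the least such function, and put $\sigma(\nu,F):=\infty$ if there is none.

Let $\varphi$ be an affine function on an integer interval $[x',x'']$. A \emph{$t$-bridge over $\varphi$} is a function $v\ge\varphi$ on this interval that equals $\varphi$ at both ends, is stable at the interior sites, and satisfies $v-\varphi\le t$ at $x'+1$ and $x''-1$. Its existence depends only on the interior columns. For deterministic $\varphi$ we have
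\be\label{bridge}
  \P(\textrm{there is no $t$-bridge over }\varphi)\le2\,\P(\sigma(\nu,F)>t).
\ee
To see this, work in the medium $f^\varphi$. Take the least half-line function issued from $x'$ to the right and the one issued from $x''$ to the left. Their minimum $w$ vanishes at both ends and is stable in between. If both initial increments are at most $t$, then $\varphi+w$ is a $t$-bridge.

\begin{lem}\label{l:step}
Let $a>0$ and $0\le F\le a/12$. Assume that
\be\label{hyp}
  \P\big(\sigma(\nu',F)>ja/12\big)\le e^{-5j},\qquad j=1,2,\dots
\ee
Let $\nu''$ be a measure on $[a,\infty)$ of total mass $\rho\in(0,\infty)$, and let $L:=1+\lceil\sqrt{72/(a\rho)}\,\rceil$. Then for all $t>0$
\[
  \P\Big(\sigma\Big(\nu'+\nu'',\,F+\frac a{12L}\Big)>(t+7)\,\frac a{12}\Big)\le e^{-t/5}.
\]
\end{lem}

\begin{proof}
By scaling we may take $a=12$. Then $F\le1$ and $\rho L(L-1)\ge6$. The medium is the union of independent \emph{weak} and \emph{strong} obstacles corresponding to $\nu'$ and $\nu''$. All bridges below are taken for the force $F$ and the weak obstacles.

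We construct a function $v$ on the blocks $[nL,(n+1)L]$, $n\ge0$, one after another. We also construct numbers $m_n$ that bound the slope with which $v$ may leave $nL$. Start with $v(0):=0$ and $m_0:=0$.

Suppose that $v(nL)$ and $m_n$ have been determined by the columns to the left of $nL$. For $j\ge1$, the \emph{trial $j$} is as follows. Look for a strong obstacle located at a point $(x,y)$ with $nL<x<(n+1)L$ and
\[
  m:=\frac{y-v(nL)}{x-nL}\in[m_n-2j,\ m_n-j].
\]
If there are several, take the lexicographically first one. Draw the segment from $(nL,v(nL))$ to $(x,y)$, and then the segment with slope
\[
  m':=m_n+11-4j
\]
from $(x,y)$ to the column $(n+1)L$. The trial succeeds if the obstacle exists and there is a $j$-bridge over each of the two segments.

The searched region has total length $jL(L-1)/2$. Given the past, the segments are independent of the weak obstacles in the block. By \eqref{bridge} and \eqref{hyp}, the conditional probability that trial $j$ fails is at most $e^{-3j}+4e^{-5j}\le10^{-j}$. So the index $J_n$ of the first successful trial satisfies
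\be\label{geom}
  \P(J_n>j\mid\textrm{past})\le10^{-j}.
\ee
Define $v$ on the block by the two bridges of trial $j=J_n$, and put
\[
  m_{n+1}:=m'-j-1=m_n+10-5j .
\]

Let us check stability at the junctions. At the strong obstacle the load is at most
\[
  (m'+j)-(m-j)+F\le(m_n+11-3j)-(m_n-3j)+1=12 .
\]
The function $v$ leaves $nL$ with slope at most $m+j\le m_n$. It reaches $(n+1)L$ with slope at least $m'-j=m_{n+1}+1$. Hence the load at each positive multiple of $L$ is at most $F-1\le0$. Thus $v$ is stable at all $x\ge1$, and $v(1)\le0$.

By \eqref{geom},
\[
  \E\big(e^{J_n-1}\mid\textrm{past}\big)\le\frac{9}{10-e}<e^{4/5}.
\]
Therefore $\exp\{(n-m_n)/5\}$ is a supermartingale starting at $1$. With probability at least $1-e^{-t/5}$ we have $m_n\ge n-t$ for all $n$. On this event both segments in block $n$ have slope at least $m_{n+1}-7\ge n+1-t-7$. Since $v$ lies above the segments,
\[
  v(x)\ge p(x):=\frac{x(x-1)}{2L}-(t+7)\,x,\qquad x\ge0 .
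\]
The function $v-p$ is non-negative, vanishes at $0$, and is at most $t+7$ at $1$. As $\Delta p=1/L$, it is stable at all $x\ge1$ for the force $F+1/L$ in the medium $f^p$. Shear invariance completes the proof.
\end{proof}

The conclusion of Lemma \ref{l:step} implies its assumptions for the new medium, the new force and any $a'\ge32a$. Indeed, $F+a/(12L)\le a'/12$ and $e^{-(32j-7)/5}\le e^{-5j}$. Moreover, $L\le11/\psi_1(a\rho)$, so the force increases by at least $a\,\psi_1(a\rho)/132$.

Let $K$ be a finite set of integers, all congruent modulo $5$, with $\rho_k>0$ for $k\in K$. Start from the empty medium and the force $0$, for which $\sigma=0$, and add the classes $k\in K$ in increasing order. We arrive at a force
\[
  F\ge\frac1{132}\sum_{k\in K}2^k\psi_1(2^k\rho_k)
\]
for which $\sigma(\nu,F)<\infty$ almost surely. Using both half-lines, we obtain a non-negative function on $\Z$ that is stable outside $\{0\}$. Lemma \ref{l:finite} gives $F\le F_c(\nu)$. Taking the supremum over $K$ and using \eqref{classes}, we conclude that
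\be\label{low1}
  F_c(\nu)\ge c\,I_1(\nu),\qquad d=1 .
\ee

\subsection{A lower bound in higher dimensions}\label{ss:low2}

We may assume $F_c(\nu)<\infty$. Fix $F>F_c(\nu)$. Our aim is to prove that $I_d(\nu)\le CF$.

For $q\in(0,1]$ put $\eta_v^q:=\Delta v-qv+F$, and call $v$ \emph{$q$-stable at $x$} if $\eta^q_v(x)\le f(x,v(x))$. The monotonicity properties remain valid. The constant $F/q$ is $q$-stable everywhere. Hence there is a least non-negative function $u_q$ that is $q$-stable everywhere. It is stationary and $0\le u_q\le F/q$.

In this subsection we write $\eta:=\eta^q_{u_q}$. If $\eta(x)$ were negative, then $u_q(x)$ would be positive and could be slightly decreased, contrary to minimality. Together with stationarity, this gives
\be\label{balance}
  \eta\ge0,\qquad \E\eta(0)=F-q\,\E u_q(0)\le F .
\ee
We will show that the obstacles force $\eta$ to take large values sufficiently often. All limits $q\to0$ are taken along $q=1/n$.

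\begin{lem}\label{l:floor}
Let $B,B'\subset\Z^d$ be finite and let $K,M>0$. For almost every configuration of the columns outside $B$, the following holds for all small $q$. If $v\ge0$ is $q$-stable outside $B$ and $\eta_v^q\le K$ on $B$, then $v\ge M$ on $B'$.
\end{lem}

\begin{proof}
Otherwise there are $q_n\to0$ and corresponding functions $v_n$ that are bounded at some site $z$. The loads at $z$ are then bounded above, because $f(z,\cdot)$ is locally bounded. Since $v_n\ge0$, the functions $v_n$ are bounded at the neighbours of $z$ and, by induction, at every site. A subsequence converges pointwise to a non-negative function that is stable outside $B$. By Lemma \ref{l:finite} this has probability zero.
\end{proof}

\subsubsection{The case $d\ge3$}

Fix $a>0$ and condition on all columns except the one over $0$. Let $\VV$ be the set of functions $v:\Z^d\to[0,F/q]$ that are $q$-stable outside $\{0\}$ and satisfy $\eta_v^q(0)\le a/2$. It is compact in the product topology and does not depend on the column over $0$. We have $\eta(0)>a/2$ exactly when $u_q\notin\VV$.

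If $\VV$ is not empty, choose $V\in\VV$ with minimal $V(0)$. By Lemma \ref{l:floor}, $V(0)\ge a$ for small $q$. Suppose that there is an obstacle of strength at least $a$ at $(0,V(0)-h)$, where $0<h\le a/(4d+2)$. Lower $V(0)$ to this obstacle. The load at $0$ becomes at most $a/2+(2d+1)h\le a$, and no other load increases. The new function is non-negative and $q$-stable everywhere. Hence $u_q(0)<V(0)$, and so $u_q\notin\VV$.

Removing the conditioning by Fatou's lemma, we obtain
\[
  \liminf_{q\to0}\P(\eta(0)>a/2)\ge1-\exp\{-s(a)/(4d+2)\}\ge c\,\psi_d(s(a)).
\]
Integration in $a$, Fatou's lemma and \eqref{balance} give $I_d(\nu)\le CF$.

\subsubsection{The case $d=2$}

To gain the logarithm we replace the single site by a square. Let $|\cdot|$ be the maximum norm and $B_r:=\{x:|x|\le r\}$.

\begin{lem}\label{l:square}
There exist absolute constants $\kappa,c_1>0$ such that for all $a>0$ and all integers $r\ge1$
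\[
  \liminf_{q\to0}\P\Big(\sum_{x\in B_{4r}}\eta(x)>\kappa a\Big)\ge1-\exp\{-2c_1r^2\log(2r)\,s(a)\}.
\]
\end{lem}

\begin{proof}
Let $G$ be the Green function of $q-\Delta$ in $B_{4r}$ with zero boundary values. We use the bounds
\begin{eqnarray*}
 &&G(x,z)\le C_1\log\frac{20r}{1+|x-z|},\qquad x,z\in B_{4r},\\
 &&G(x,z)\ge c_1,\qquad G(x,x)\ge c_1\log(2r),\qquad x,z\in B_{2r}.
\end{eqnarray*}
For $q=0$ they are standard estimates for planar simple random walk, see \cite[Chapters 4 and 6]{LL}. By continuity they hold, with absolute constants, for all $q$ that are small enough in terms of $r$. Since $|x-z|\ge\big||x|-|z|\big|$, the first bound implies
\be\label{circles}
  \sum_{j=0}^{2r}\max_{|z|=j}G(z,x)\le C_2\,r,\qquad x\in B_{4r}.
\ee
Set $\kappa:=c_1/(5C_2)$.

Condition on the columns outside $B_r$. Let $\VV$ be the compact set of functions $v:\Z^2\to[0,F/q]$ that are $q$-stable outside $B_r$ and satisfy $\sum_{B_{4r}}(\eta_v^q)_+\le\kappa a$. The event in the lemma is $\{u_q\notin\VV\}$. We may assume that $\VV$ is not empty and choose $V\in\VV$ minimizing $\sum_{B_r}V$. By Lemma \ref{l:floor}, for small $q$,
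\be\label{high}
  V\ge C_1a\log(20r)\quad\textrm{on }B_{4r}.
\ee

We now transfer the load of $V$ to one site. Put $\zeta:=(\eta_V^q)_+\one_{B_{4r}}$. For $x\in B_r$ and $A\in[a/2,a]$ define
\[
  \phi:=G\big(A\one_{\{x\}}-\zeta\big),
\]
with $\phi=0$ outside $B_{4r}$. By \eqref{circles} there is $j\in(r,2r]$ such that $G\zeta\le C_2\kappa a$ on $\{|z|=j\}$. On this contour $\phi\ge c_1a/2-c_1a/5>0$. Again by \eqref{circles},
\be\label{gain}
  \sum_{B_r}\phi\ge2c_1ar^2-8C_2r^2\kappa a>0 .
\ee
Let $\tilde\phi:=\phi$ on $B_j$ and $\tilde\phi:=\phi_+$ outside $B_j$, and put $v:=V-\tilde\phi$. By \eqref{high}, $v\ge0$.

There are two types of sites. If $z\in B_{4r}$ and $\tilde\phi(z)=\phi(z)$, then the inequality $\tilde\phi\ge\phi$ gives
\[
  \eta_v^q(z)\le\eta_V^q(z)+(q-\Delta)\phi(z)\le A\one_{\{x\}}(z).
\]
Every other site $z$ lies outside $B_j$ and has $\tilde\phi(z)=0$, while $\tilde\phi\ge0$ at its neighbours. There $v$ is $q$-stable because $V$ is.

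Consequently, $v$ is $q$-stable everywhere as soon as the column over $x$ has an obstacle of strength at least $a$ at the height
\be\label{window}
  v(x)=V(x)+G\zeta(x)-A\,G(x,x).
\ee
In that case $u_q\le v$. By \eqref{gain}, $\sum_{B_r}u_q<\sum_{B_r}V$, so that $u_q\notin\VV$.

As $A$ varies, the height \eqref{window} runs through an interval of length at least $\frac12c_1a\log(2r)$. There are more than $4r^2$ choices of $x$, and the intervals do not depend on the columns over $B_r$. So the conditional probability that none of them contains a suitable obstacle is at most $\exp\{-2c_1r^2\log(2r)s(a)\}$. Fatou's lemma removes the conditioning.
\end{proof}

It remains to add the contributions of different scales without counting the same load repeatedly. For $k\ge0$ let
\[
  r_k:=2^k,\qquad \lambda_k:=2^{k+1}F,\qquad b_k:=256\,r_k^2\lambda_k/\kappa=8^kb_0 .
\]
Let $M_k$ be the average of $\eta$ over the square $\{-8r_k,\dots,8r_k-1\}^2$, which contains $B_{4r_k}$. Lemma \ref{l:square} with $a=b_k$ shows that
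\[
  \liminf_{q\to0}\P(M_k>\lambda_k)\ge1-e^{-t_k},\qquad t_k:=2c_1r_k^2\log(2r_k)\,s(b_k).
\]
By \eqref{balance} and Markov's inequality the left hand side is at most $1/2$. Hence $t_k\le\log2$ and $1-e^{-t_k}\ge t_k/2$.

For $k\ge1$, the variable $M_k$ is the average of four variables distributed as $M_{k-1}$. Jensen's inequality yields
\begin{eqnarray*}
  \lambda_{k-1}\P(M_k>\lambda_k)&\le&\E\min(M_k,\lambda_k)-\E\min(M_k,\lambda_{k-1})\\
  &\le&\E\min(M_k,\lambda_k)-\E\min(M_{k-1},\lambda_{k-1}).
\end{eqnarray*}
The last expression telescopes, and its sum over $k$ is at most $F$. Letting $q\to0$, we get $\sum_{k\ge1}\lambda_kt_k\le4F$, and therefore
\[
  \sum_{k\ge1}k\,b_k\,s(b_k)\le CF .
\]
By concavity,
\be\label{tangent}
  \psi_2(s)\le\eps+s\log(1/\eps),\qquad s\ge0,\quad 0<\eps\le1 .
\ee
We use this with $\eps=16^{-k}$. Since $s(a)\le8s(b_k)$ on $[b_k,b_{k+1}]$ and $b_0=512F/\kappa$,
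\[
  I_2(\nu)\le b_1+56\sum_{k\ge1}b_k\big(16^{-k}+k\,s(b_k)\log16\big)\le CF .
\]

In both cases $F>F_c(\nu)$ was arbitrary. Thus
\be\label{low2}
  F_c(\nu)\ge c\,I_d(\nu),\qquad d\ge2 .
\ee

\subsection{An upper bound}\label{ss:upper}

Assume that $I_d(\nu)<\infty$ and fix $F>0$. By \eqref{decay}, $\int_1^\infty\bar\nu(\eps y)\,dy<\infty$ for every $\eps>0$. Hence, almost surely, $f(x,y)=o(|y|)$ as $|y|\to\infty$ in each column.

Let $A\subset\Z^d$ be finite and let $b$ be a function on its complement. Among the real-valued functions that equal $b$ outside $A$ and are stable on $A$ there is a least one, which we denote by $W(A,b)$. By monotonicity, it is enough to check that this family is non-empty and bounded below. It contains the solution $v^0$ of $\Delta v^0+F=0$ on $A$. For any member $v$, the function $H:=v^0-\min(v,v^0)\ge0$ vanishes outside $A$ and satisfies
\[
  -\Delta H(x)\le f(x,v^0(x)-H(x))\le K_\eps+\eps H(x),\qquad x\in A,
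\]
where $K_\eps$ does not depend on $v$. Applying the Green operator of $A$ and choosing $\eps$ small, we get a bound for $\max H$ that does not depend on $v$.

Let $D:=\{1,\dots,L\}^d$ and $w:=W(D,0)$. As in \eqref{balance}, minimality implies $\eta_w\ge0$ on $D$. In this subsection $G$ denotes the inverse of $-\Delta$ on $D$ with zero boundary values, and $G_S$ is its principal submatrix indexed by $S\subset D$.

The next lemma is the main step. Counting arguments for the critical force appear in the physics literature, in \cite{HM} for a line among point obstacles and in \cite{FLRT} for Gaussian media, where the Kac--Rice formula is used. Here we count only the positions of the sites whose load has a prescribed size. All other sites are eliminated by minimality.

\begin{lem}\label{l:det}
For every $a>0$ and every $S\subset D$,
\[
  \P\big(\eta_w(x)\in[a,2a)\textrm{ for all }x\in S\big)\le s(a)^{|S|}\det G_S .
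\]
\end{lem}

\begin{proof}
For $y\in\R^S$ let $b^y$ equal $y$ on $S$ and $0$ outside $D$. Put
\[
  W^y:=W(D\setminus S,b^y),\qquad \Phi(y):=\big(\Delta W^y(x)+F\big)_{x\in S}.
\]
The random map $\Phi$ does not depend on the columns over $S$.

If $y$ is the restriction of $w$ to $S$, then $W^y=w$. Indeed, $W^y\le w$ by the minimality of $W^y$. The two functions agree on $S$, so $W^y$ is stable on $S$ as well. Hence $W^y\ge w$ by the minimality of $w$.

Thus, on the event in the lemma, there are obstacles of strength at least $a$ at some points $(x,y_x)$, $x\in S$, such that $\Phi(y)\in Q:=[a,2a)^S$. By the independence of the columns, the expected number of such collections of obstacles is
\be\label{count}
  \bar\nu(a)^{|S|}\int_{\R^S}\P(\Phi(y)\in Q)\,dy .
\ee

Fix $y$, and let $h$ be the function that is harmonic on $D\setminus S$ and equals $b^y$ elsewhere. Subtracting $h$ does not change the loads on $D\setminus S$. Therefore $W^y-h$ is the function $W^0$ of the medium $f^h$. On $D$ we have $h=G(-\Delta h)$, where $\Delta h$ vanishes on $D\setminus S$. So the restriction of $\Delta h$ to $S$ is $-G_S^{-1}y$. By shear invariance, $\Phi(y)$ has the same law as $\Phi(0)-G_S^{-1}y$. Fubini's theorem now gives
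\[
  \int_{\R^S}\P(\Phi(y)\in Q)\,dy=\E\,{\rm Vol}\big(G_S(\Phi(0)-Q)\big)=a^{|S|}\det G_S .
\]
Substituting this into \eqref{count} proves the lemma.
\end{proof}

Let $n(a)$ be the number of sites of $D$ with $\eta_w(x)\in[a,2a)$. Summing Lemma \ref{l:det} over all $S$, we obtain
\[
  \E2^{n(a)}\le\sum_{S\subset D}s(a)^{|S|}\det G_S=\det\big({\rm Id}+s(a)G\big).
\]
The eigenvalues of $G^{-1}$ are
\[
  \sum_{i=1}^d4\sin^2\frac{\pi j_i}{2L+2}\ \ge\ \frac{\|j\|^2}{L^2},\qquad j\in\{1,\dots,L\}^d,
\]
where $\|\cdot\|$ is the Euclidean norm. Hence, by Jensen's inequality,
\[
  \E n(a)\le\frac{L^d}{\log2}\int_{[0,1]^d}\log\Big(1+\frac{s(a)}{\|\theta\|^2}\Big)\,d\theta .
\]
For $s=s(a)\le1$ the integral is at most $C\psi_d(s)$. Indeed, it is bounded by $\pi\sqrt s$ if $d=1$, by $\frac\pi4\int_0^2\log(1+s/r)\,dr$ if $d=2$, and by $s\int_{[0,1]^d}\|\theta\|^{-2}d\theta$ if $d\ge3$. For $s(a)>1$ we simply use $n(a)\le L^d$. In all cases $\E n(a)\le CL^d\psi_d(s(a))$, and \eqref{dyadic} gives
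\be\label{total}
  \E\sum_{x\in D}\eta_w(x)\le\sum_k2^{k+1}\,\E n(2^k)\le C\,I_d(\nu)\,L^d .
\ee

The function $\tau:=G\one_D$ satisfies $0\le\tau\le L^2$, by comparison with $x_1(L+1-x_1)/2$. It also satisfies $\sum_D\tau\ge cL^{d+2}$, as one sees by projecting $\one_D$ on the first eigenfunction. Since $w=F\tau-G\eta_w$ on $D$, we have $w\le FL^2$ and, by \eqref{total},
\be\label{mean}
  \E\sum_{D}w=F\sum_D\tau-\E\sum_D\tau\,\eta_w\ge\big(cF-C\,I_d(\nu)\big)L^{d+2}.
\ee

Suppose now that a barrier exists almost surely, and let $u$ be the least one. The function $u\one_D$ is stable on $D$, so $w\le u$. By stationarity and dominated convergence,
\[
  \E\sum_Dw\le L^d\,\E\min(u(0),FL^2)=o(L^{d+2}),\qquad\textrm{as }L\to\infty .
\]
Comparison with \eqref{mean} shows that $F\le CI_d(\nu)$. Therefore,
\be\label{up}
  F_c(\nu)\le C\,I_d(\nu).
\ee

\subsection{Proof of Theorem \ref{t:main}}

The lower bound is \eqref{low1} for $d=1$ and \eqref{low2} for $d\ge2$. The upper bound is \eqref{up} if $I_d(\nu)<\infty$ and is trivial otherwise. \hfill$\Box$

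\subsection{Proof of Theorem \ref{t:lattice}}

Subtracting a constant from $\xi$ shifts $\Fl$ by the same constant and does not affect \eqref{crit}. So we may assume that the essential infimum of $\xi$ is zero. Define $\nu$ by
\be\label{nuxi}
  \bar\nu(a):=-\log\P(\xi<a),\qquad a>0 .
\ee
In the corresponding Poisson medium, the variables
\be\label{coupling}
  \xi(x,j):=\max_{j\le y<j+1}f(x,y)
\ee
are independent and distributed as $\xi$.

If $v$ is a Poisson barrier for the force $F$, then $\lfloor v\rfloor$ is a lattice barrier for $F-2d$. Conversely, take a lattice barrier for $F$ and move each height $j$ to a point where the maximum in \eqref{coupling} is attained. This gives a Poisson barrier for $F-2d$. Hence
\[
  F_c(\nu)-2d\le\Fl\le F_c(\nu)+2d .
\]
By Theorem \ref{t:main}, it remains to show that $I_d(\nu)<\infty$ is equivalent to \eqref{crit}.

Only large $a$ matter, since $\psi_d\le1$. For such $a$,
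\[
  a\,\P(\xi\ge a)\le s(a)\le2a\,\P(\xi\ge a).
\]
If \eqref{crit} holds, then $I_d(\nu)$ is finite because $\psi_1(s)\le\sqrt s$, $\psi_d(s)\le s$ for $d\ge3$, and $\psi_2(s)\le a^{-2}+2s\log a$ by \eqref{tangent}. Conversely, let $I_d(\nu)<\infty$. By \eqref{decay}, $s(a)\le1/a$ for large $a$. Then $\psi_d(s(a))$ equals $\sqrt{s(a)}$ for $d=1$, is at least $s(a)\log a$ for $d=2$, and equals $s(a)$ for $d\ge3$. Integrating, we obtain \eqref{crit}. \hfill$\Box$

\subsection{Proof of Theorem \ref{t:motion}}

{\bf Part (i).} The heights increase to limits $u_\infty(x)\le\infty$. If $u_\infty(x)$ is finite, then the right hand side of \eqref{ode} at $x$ has a limit in $[0,\infty]$, and this limit must be zero. So $u_\infty$ is finite at the neighbours of $x$, and $\Delta u_\infty(x)+F\le g(x,u_\infty(x))$. By induction this holds at all sites. Then $\lfloor u_\infty\rfloor$ is a lattice barrier for the force $F-2d>\Fl$. By the zero--one law, which holds in the lattice medium for the same reason as before, this event has probability zero.
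\medskip

{\bf Part (ii).} Let $K:=2\,\E\xi$ and $F':=F-K$. We may assume $F'\ge0$. The variable $\xi':=\xi\one_{\{\xi>K\}}$ vanishes with probability at least $1/2$. Define $\nu$ by \eqref{nuxi} for $\xi'$. Then $\nu$ is finite and $\bar\nu(a)\le2\,\P(\xi\ge a)$. Enlarging the probability space, we may assume that the field $\xi'$ is obtained from a Poisson medium by \eqref{coupling}.

Take a Lipschitz function $\chi$ with $\one_{[-1,1]}\le\chi\le\one_{[-2,2]}$ and put
\[
  h(x,y):=\sum_{(x,y',a)}a\,\chi(y-y'),
\]
where the sum is over the obstacles in the column over $x$. Then $g\le K+h$, and the law of $h$ is shear invariant.

For a function $k(x,y)\ge0$ that is locally Lipschitz in $y$, call $v\ge0$ a \emph{supersolution for $k$} if
\[
  \partial_tv_t(x)\ge\big(\Delta v_t(x)+F'-k(x,v_t(x))\big)_+ .
\]
Solve the corresponding equation in a finite box with zero initial and boundary values. This is a cooperative system of ordinary differential equations. By the comparison principle, its solution increases with the box and lies below every supersolution, in particular below $F't$. The limit $U[k]$ solves the equation on $\Z^d$ and is the least supersolution. It is non-increasing in $k$.

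Let $U:=U[h]$. Then $u\ge U$. The field $U_t$ is stationary and bounded, so $\E\Delta U_t(0)=0$ and
\be\label{speed}
  \E u_t(x)\ge\E U_t(0)\ge F't-\int_0^t\E h(0,U_r(0))\,dr .
\ee
Let $U^{y,a}$ be the least solution after the obstacle $(0,y,a)$ is added. The Mecke formula \cite[Theorem 4.1]{LP} gives
\be\label{mecke}
  \E h(0,U_t(0))=\int a\ \E\!\int_\R\chi\big(U_t^{y,a}(0)-y\big)\,dy\ \nu(da).
\ee
Put $U^a:=U[h+a\one_{\{x=0\}}]$. Since $U^a\le U^{y,a}\le U$, the inner integral in \eqref{mecke} is at most $U_t(0)-U^a_t(0)+4$.

As $d\ge3$, the whole lattice has a Green function $\Gamma\ge0$ with $-\Delta\Gamma=\one_{\{0\}}$. The function $U^a+a\Gamma$ is a supersolution for the sheared medium $h(x,y-a\Gamma(x))$, which has the law of $h$. Consequently,
\[
  \E U_t(0)\le\E U_t^a(0)+a\,\Gamma(0).
\]
Substituting these estimates into \eqref{mecke}, we find
\[
  \E h(0,U_t(0))\le\int\big(\Gamma(0)a^2+4a\big)\,\nu(da)\le2\,\Gamma(0)\,\E\xi^2+8\,\E\xi .
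\]
Together with \eqref{speed}, this proves the theorem. \hfill$\Box$

\end{document}
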